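\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}
\newtheorem{example}[defi]{Example}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\iso}{\cong}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\up}{{\uparrow}}

\begin{document}

\title{Units of Order $p^2$ in $\Z\Sym_n$ and the Zassenhaus Problem\\ for a Prescribed Subgroup}
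\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ and all large $n$ we construct a unit of order $p^2$ and augmentation one in $\Z\Sym_n$ which is not rationally conjugate to a group element. We also show that every finite group $H$ of composite order, $C_p\times C_p$ included, occurs as a group of units of augmentation one in some $\Z G$ without being rationally conjugate to a subgroup of $G$. If $H$ is solvable, $G$ can be chosen solvable.
\end{abstract}

\section{Introduction and Outline}

Basic orders for the defect two blocks of $\Z_p\Sym_n$ were determined by Eisele \cite{Eis}, using the theory of \cite{Ple}. Descriptions of this kind are a principal tool for finding the finite subgroups of $\V(\Z G)$, the group of units of augmentation one in the integral group ring of a finite group $G$ (see \cite{EM2,EM3}). The Zassenhaus conjectures predicted that these are conjugate in $\Q G$ to subgroups of $G$. This holds for nilpotent $G$ by \cite{Wei}. Roggenkamp and Scott refuted it for subgroups of order $|G|$ (see \cite{MdR}), and Eisele and Margolis \cite{EM1} for a cyclic subgroup of order $7\cdot 19$.

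The case of a single unit of \emph{prime power} order is recorded as open in \cite{MdR} and \cite{EM2}. The answer is positive, for instance, if $G$ is nilpotent-by-nilpotent \cite{DJ}, or if the unit has order $p$ and $p^2\nmid |G|$ \cite{EM2}. We prove the following.
\begin{enumerate}
\item[(A)] \emph{Let $p$ be a prime and $a\geq 2$. Every finite list of non-zero integers with sum one is, for all large $n$, the list of non-zero partial augmentations of a unit of order $p^a$ in $\V(\Z\Sym_n)$} (Theorem \ref{thm_sym}). A conjugate of a group element has the list $(1)$, so the first Zassenhaus conjecture fails for units of order $p^2$, at every prime.
\item[(B)] \emph{Let $H$ be a finite group whose order is neither one nor a prime. Then some $\V(\Z G)$ has a subgroup isomorphic to $H$ which is not conjugate in $\Q G$ to a subgroup of $G$. If $H$ is solvable, then $G$ may be chosen solvable} (Theorem \ref{thm_all}).
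\end{enumerate}
Subgroups of prime order are not treated here, and we make no attempt to keep $n$ or $|G|$ small.

As in \cite{CW} and \cite{EM1}, the units come from bimodules which are built at each prime and then glued. We need neither basic orders nor decomposition numbers to build them. Section \ref{sec_real} shows that a formal difference of bimodules suffices, provided that the subtracted term has no coinvariants and that $H$ acts almost freely on the relevant simple modules. In Section \ref{sec_main} we find such differences. For $C_{p^2}$ they exist because an inflation map vanishes. For $C_p\times C_p$ they come from an explicit complex which links the two non-degenerate binary quadratic forms over $\F_p$. The closing example shows that for $p=2$ this link is already visible in the defect two orders of \cite{Eis}. We use the following standard results.

\begin{remark}[Known facts]\label{known}
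\begin{enumerate}
\item[(i)] An $RH$-$RG$-bimodule which is free of rank one over $RG$ is of the form ${}_\alpha RG$, where $H$ acts on the left through a homomorphism $\alpha:H\to (RG)^\times$. Two of these are isomorphic if and only if the homomorphisms are conjugate. The trace of $m\mapsto \alpha(h)mg^{-1}$ is $|C_G(g)|\cdot\eps_g(\alpha(h))$, where the partial augmentation $\eps_g$ sums the coefficients over the class of $g$. So over a field of characteristic zero, partial augmentations determine $\alpha$ up to conjugacy (see \cite[Section 2]{MdR}).
\item[(ii)] The indecomposable projective $\Z_\ell G$-modules have linearly independent characters. These span, over $\Z$, every rational-valued virtual character which vanishes on the $\ell$-singular elements (see \cite[Chapters 14--16]{Ser} for a splitting ring, and take Galois orbit sums).
\item[(iii)] The reduced norm of a central simple algebra over an $\ell$-adic field is surjective. If no simple factor of a semisimple $\Q$-algebra is a division ring, then its group of elements of reduced norm one is dense in the corresponding group over the finite adeles (strong approximation, \cite[Theorem 7.12]{PR}).
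\item[(iv)] Let $\Gamma$ act on a finite set $\Omega$. Over an algebraically closed field, every simple module of $L^\Omega\rtimes\Gamma$ is induced from a module $\left(\bigotimes_{\omega}t(\omega)\right)\otimes W$ of $L^\Omega\rtimes \Gamma_t$. Here $t$ is a family of simple $L$-modules, its stabilizer $\Gamma_t$ permutes the tensor factors, and $W$ is a $\Gamma_t$-module (see \cite[Section 4.3]{JK}).
\end{enumerate}
\end{remark}

\section{Notation}

The letters $p$ and $\ell$ denote primes, and $G$, $H$, $L$ finite groups. We write $\Sym_n$ for the symmetric group and $\Alt(\Omega)$ for the alternating group on a set $\Omega$. By $\OO$ we mean the valuation ring of a finite unramified extension of $\Q_\ell$ or $\Q_p$, and $k$ is an algebraically closed field. In the presence of $\OO$ it is the algebraic closure of the residue field. \emph{Rationally conjugate} means conjugate by a unit of $\Q G$.

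\begin{defi}
An \emph{$(H,L)$-lattice} over a commutative ring $R$ is a finitely generated left $R[H\times L]$-module $M$ which is projective over $RL$. We view it as a bimodule via $hmy^{-1}=(h,y)m$, and put $M_L:=M\otimes_{RL}R$. We call $M$ \emph{null} if $M_L=0$, and \emph{normalized} if $M_L$ is the trivial $RH$-module $R$.
\end{defi}

The character of $M$ is denoted by $\chi_M$, and that of ${}_\alpha RL$ by $\chi_\alpha$. In particular $\chi_1$ belongs to the trivial homomorphism. For a complex $C$, $\chi_C$ is the alternating sum of the characters of its rational homology. For a class function $\theta$ on $H\times L$ we put
\begin{equation}
\eps_y(\theta,h):=\theta(h,y)/|C_L(y)|.
\end{equation}
Sums over $y$ run over representatives of the classes of $L$. Thus $M_L$ has the character $h\mapsto\sum_y\eps_y(\chi_M,h)$.

\section{Some Facts about Lattices}

For a simple $kH$-module $S$ let $P(S)$ be its projective cover. If $D$ is a simple left $kG$-module, let $P(S,D)$ be the projective cover of the simple $k[H\times G]$-module $\Hom_k(D,S)$. We count projective summands by means of the trace map, as in \cite{Rob}.

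\begin{lemma}\label{lem_mult}
\begin{enumerate}
\item[(i)] Let $M$ be an $(H,G)$-lattice over $k$. The multiplicity of $P(S,D)$ as a summand of $M$ equals that of $P(S)$ as a summand of $M\otimes_{kG}D$.
\item[(ii)] If an $\OO G$-lattice $M$ has no non-zero projective summand, then neither has $k\otimes_\OO M$.
\end{enumerate}
\begin{proof}
A non-zero map to a simple module which factors through a projective lifts to a surjection onto the projective cover. So the multiplicity of that cover is the dimension of the space of such maps, which is the image of the trace map. In (i), the trace map of $G$ has image
$\Hom_{kG}(M,\Hom_k(D,S))=\Hom_k(M\otimes_{kG}D,S)$,
since $M$ is projective over $kG$. Applying the trace map of $H$ gives the claim.

The image of the trace map is compatible with field extensions. So if $k\otimes_\OO M$ has a projective summand, then some $\OO$-linear map from $M$ to $\OO G$ modulo its radical has non-zero trace. Lift it to a linear map $M\to\OO G$ and take the trace. The image of the result is not contained in the radical. Hence $M$ maps onto an indecomposable projective module.
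\end{proof}
\end{lemma}

\begin{lemma}\label{lem_complex}
Let $H\neq 1$ be a $p$-group and $\Z_p\subseteq\OO$. Let $C$ be a complex of $\OO[H\times L]$-modules which is perfect over $\OO L$. Assume that the homology of $C\otimes^{\mathbf L}_{\OO L}\OO$ is the trivial module $\OO$, in degree zero. Then $\chi_C=\chi_{M^+}-\chi_{M^-}$ for a normalized lattice $M^+$ and a null lattice $M^-$.
\begin{proof}
Truncate a projective resolution of $C$ in a large even degree $j$. This replaces $C$ by a bounded complex $0\to Z\to F_{j-1}\to F_{j-2}\to\cdots$ with finitely generated projective $F_i$. Since $C$ is perfect over $\OO L$, $Z$ is an $(H,L)$-lattice. It embeds in the projective module $\OO H\otimes_\OO Z$ by $z\mapsto\sum_h h\otimes h^{-1}z$, and this map splits over $\OO L$. Iterating, we get an exact sequence of $(H,L)$-lattices
\begin{equation}
0\to Z\to T_{j-1}\to\cdots\to T_0\to M\to 0
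\end{equation}
with projective $T_i$. Now take $L$-coinvariants in both complexes. Up to projective summands, $Z_L$ is the $j$-th Heller translate both of $\OO$ and of $M_L$. So $M_L$ is the sum of $\OO$ and a projective module.

Remove all projective summands from $M$. By Lemma \ref{lem_mult}, with $D$ trivial, we then have $M_L\iso\OO$. Also $\chi_C-\chi_M=\chi_{\Pi^+}-\chi_{\Pi^-}$ for projective modules $\Pi^\pm$ without a common summand. The lattices $\Pi^+_L$ and $\Pi^-_L$ have equal rank, and only one indecomposable projective is not null. So both $\Pi^\pm$ are null. Put $M^+=M\oplus\Pi^+$ and $M^-=\Pi^-$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem_descent}
Let $\OO$ have degree two over $\Z_p$, with Frobenius automorphism $\sigma$. An $\OO G$-lattice $M$ with ${}^\sigma M\iso M$ is obtained from a $\Z_pG$-lattice by extension of scalars.
\begin{proof}
Every indecomposable $\OO G$-lattice is a summand of $\OO\otimes X$ for an indecomposable $\Z_pG$-lattice $X$. Modulo its radical, $\End(X)$ is a finite field. So $\OO\otimes X$ is indecomposable, or the sum of two non-isomorphic conjugate indecomposables. Now apply the Krull--Schmidt theorem.
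\end{proof}
\end{lemma}

\section{A Theorem on Realizing Characters by Units}\label{sec_real}

\begin{defi}\label{def_stable}
A \emph{stable homomorphism} from $H$ to $L$ is a class function $\theta$ on $H\times L$ with the following properties.
\begin{enumerate}
\item[(i)] $\theta=\chi_{W^+}-\chi_{W^-}$ for $\Q[H\times L]$-modules $W^\pm$, the function $\theta(1,-)$ is the regular character of $L$, and $\sum_y\eps_y(\theta,h)=1$ for all $h$.
\item[(ii)] For every prime $\ell$ there are a normalized $(H,L)$-lattice $M^+$ and a null $(H,L)$-lattice $M^-$ over $\Z_\ell$ with $\theta=\chi_{M^+}-\chi_{M^-}$.
\end{enumerate}
\end{defi}

\begin{remark}\label{rem_good}
If (i) holds and $\theta$ vanishes on the $\ell$-singular elements, then (ii) holds at $\ell$. Indeed, by Remark \ref{known} (ii) we may take projective $M^\pm$ without a common summand. We have $\ell\nmid|H|$, as $\theta(h,-)\neq 0$ for all $h$. The coinvariants of the non-null indecomposable projectives are thus the distinct irreducible $\Z_\ell H$-lattices, and the last condition in (i) shows that $M^+$ is normalized and $M^-$ is null.

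For $\ell\nmid|H||L|$ these lattices have ranks at most $\dim W^\pm$. So for a stable homomorphism one can choose all the $M^\pm$ with ranks bounded independently of $\ell$.
\end{remark}

\begin{defi}
Let $G$ contain $H\times L$ as a subgroup, and let $L\leq N\trianglelefteq G$. We call $(G,N)$ \emph{$\delta$-free} if the following holds for every algebraically closed field $k$. Each simple $kG$-module $D$ on which $N$ acts non-trivially decomposes over $H\times L$ as $D'\oplus D''$, where $D'$ is induced from $L$ and $\dim D''\leq\delta\dim D$.
\end{defi}

\begin{theorem}\label{thm_real}
Let $\theta$ be a stable homomorphism from $H\neq 1$ to $L$. There is a $\delta>0$ such that for every $\delta$-free pair $(G,N)$ there is an injective homomorphism $\alpha:H\to\V(\Z G)$ with
\begin{equation}\label{eq_pa}
\eps_g(\alpha(h))=\sum_{y:\ hy\textrm{ conjugate to }g}\eps_y(\theta,h)\qquad\textrm{for all } h\in H,\ g\in G.
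\end{equation}
\begin{proof}
Let $c$ bound the dimensions of $W^\pm$ and the ranks of all the $M^\pm$. Put $\delta=1/(3c|H|)$ and $\bar G=G/N$. For an $(H,L)$-lattice $M$ over $R$ define the $(H,G)$-lattice
\begin{equation}
M\up:=M\otimes_{RL}RG,\qquad h(m\otimes g)=hm\otimes hg.
\end{equation}
Write $M$ as a summand of a free $RL$-module, and describe the action of $h$, extended by zero, by a matrix over $RL$. Then $\eps_y(\chi_M,h)$ is $\eps_y$ of the trace of this matrix. On $M\up$ the matrix gets multiplied by $h$. So for $\Theta:=\chi_{W^+\up}-\chi_{W^-\up}$ the number $\eps_g(\Theta,h)$ is the right hand side of (\ref{eq_pa}). In particular $\Theta(1,-)$ is the regular character.

Let $D$ be a simple $kG$-module of dimension $d$ on which $N$ acts non-trivially. Then $M\up\otimes_G D=M\otimes_LD'\oplus M\otimes_LD''$, and the first summand is free over $kH$. For $M=M^\pm$ we find that
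\begin{equation}\label{eq_almost}
M^\pm\up\otimes_GD\ \textrm{ is free over $kH$ up to a summand of dimension at most }c\delta d.
\end{equation}
Call the dimensions of these two modules $d^\pm$. Over $L$ the lattice $M^+$ is the sum of $M^-$ and the regular module, so $d^+-d^-=d$. The same holds for $W^\pm$ in characteristic zero.

\emph{The local step.} Fix $\ell$ and write $M^\pm\up=X^\pm\oplus\Pi^\pm$, where $\Pi^\pm$ is projective over $\Z_\ell[H\times G]$ and $X^\pm$ has no projective summand. The projective module $\Pi':=\Z_\ell H\otimes_{\Z_\ell}X^-$ maps onto $X^-$. The kernel $X'$ is an $(H,G)$-lattice, and
\begin{equation}
\Theta=\chi_{X^+}+\chi_{X'}+\left(\chi_{\Pi^+}-\chi_{\Pi^-}-\chi_{\Pi'}\right).
\end{equation}
We claim that $\Pi^-\oplus\Pi'$ is a summand of $\Pi^+$. It suffices to compare the multiplicities of each $P(S,D)$ over $k$, which we do by Lemma \ref{lem_mult}. If $N$ acts trivially on $D$, then $M^-\up\otimes_GD=0$ because $M^-$ is null. So $P(S,D)$ occurs in neither $\Pi^-$ nor $\Pi'$. Otherwise, $X^-\otimes_GD$ has no projective summand, and so has dimension at most $c\delta d$ by (\ref{eq_almost}). The multiplicity in $\Pi^+$ minus those in $\Pi^-$ and $\Pi'$ is therefore at least
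\begin{equation}
\dim S\cdot\left(\frac{d^+-c\delta d}{|H|}-\left(\frac{d^-}{|H|}+c\delta d\right)-c\delta d\right)\geq \dim S\cdot d\cdot\left(\frac1{|H|}-3c\delta\right)=0.
\end{equation}
This proves the claim. Write $\Pi^+\iso\Pi^-\oplus\Pi'\oplus\Pi$.

The lattice $X:=X^+\oplus X'\oplus\Pi$ has character $\Theta$. Over $\Z_\ell G$ it is projective with regular character, hence free of rank one. So it defines a homomorphism $\alpha_\ell:H\to(\Z_\ell G)^\times$. The $N$-coinvariants of $M^-\up$ vanish, and hence so do those of $\Pi^-$, $\Pi'$ and $X'$. It follows that
$X_N\iso(M^+\up)_N\iso M^+_L\otimes\Z_\ell\bar G=\Z_\ell\bar G$,
with $H$ acting through the natural map $H\to\bar G$. Units of $\Z_\ell\bar G$ lift to units of $\Z_\ell G$. So after conjugation we may assume that $\alpha_\ell$ lifts this natural map.

\emph{The global step.} We now know that $\Theta$ is a proper character. Being a difference of characters of rational modules, it is afforded by a $\Q[H\times G]$-module. This gives $\beta:H\to(\Q G)^\times$, conjugate in $\Q_\ell G$ to $\alpha_\ell$ for each $\ell$. Write $\Q G=\Q\bar G\times B$. We may assume that the first component of $\beta$ is the natural map. Then there are units $z_\ell\in 1\times(\Q_\ell\otimes B)^\times$ with $z_\ell^{-1}\beta(H)z_\ell\subseteq\Z_\ell G$, and we can take $z_\ell=1$ for almost all $\ell$.

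Let $e$ be the $B$-component of $|H|^{-1}\sum_h\beta(h)$. By (\ref{eq_almost}) for $W^\pm$, the rank of $e$ on a simple $\C\otimes B$-module of dimension $d$ differs from $d/|H|$ by at most $2c\delta d=2d/(3|H|)$. So $e$ is neither $0$ nor $1$ in any simple factor of $B$. In particular no factor is a division ring.

The elements $b+(1-e)$ with $b\in(\Q_\ell\otimes eBe)^\times$ centralize the $B$-component of $\beta(H)$. By Remark \ref{known} (iii), their reduced norms exhaust the central units of $\Q_\ell\otimes B$. Multiplying $z_\ell$ from the left by such an element, we may assume that it has reduced norm one. Strong approximation now yields $z\in 1\times B^\times$ with $z\in z_\ell\cdot(\Z_\ell G)^\times$ for all $\ell$. Then $\alpha:=z^{-1}\beta z$ has values in every $\Z_\ell G$, and so in $\Z G$. It satisfies (\ref{eq_pa}). That formula shows that $\alpha(h)$ has augmentation one, and that $\eps_1(\alpha(h))=0$ for $h\neq1$. Hence $\alpha$ is injective.
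\end{proof}
\end{theorem}

The next two lemmas supply $\delta$-free pairs. In both, $H$, $L$ and $\delta>0$ are arbitrary.

\begin{lemma}\label{lem_wreath}
Put $\tilde L=L\wr C_{|L|}$ and embed $L$ diagonally in it. For a prime $r$ let $E=\F_rH$, let $\Gamma=E\rtimes H$ act on the set $E$ by affine maps, and put
\begin{equation}
G=\tilde L^E\rtimes\Gamma,\qquad N=[\tilde L,\tilde L]^E.
\end{equation}
Place $L$ in the coordinate $0\in E$. If $r\geq2|H|/\delta$, then $(G,N)$ is $\delta$-free.
\begin{proof}
The diagonal copy of $L$ has trivial image in the abelianization of $\tilde L$. So $L\leq N$, and $L$ commutes with $H$ because $H$ fixes $0$. Let $D$ be as in Remark \ref{known} (iv). If $N$ acts non-trivially, then some $t(\omega)$ has dimension at least two. Fix a basis of each simple $k\tilde L$-module. Let $\mathcal B$ be the set of functions $b$ obtained by choosing a family $t'$ in the $\Gamma$-orbit of $t$, and a basis vector $b(\omega)$ of $t'(\omega)$ for every $\omega\in E$. Then $D=\bigoplus_{b\in\mathcal B}D_b$ for subspaces $D_b$ of equal dimension, which $\Gamma$ permutes as it permutes $\mathcal B$.

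Let $1\neq h\in H$ and $b\in\mathcal B$. The set of $v\in E$ such that $h$ fixes the translate of $b$ by $v$ is empty or a coset of a subspace. So $h$ fixes a proportion of at most $1/r$ of the $E$-orbit of $b$, unless it fixes the whole orbit. In that case $b$ is constant on the cosets of $(h-1)E\neq0$. Consider a coset containing an $\omega$ with $\dim t'(\omega)\geq2$. It shows that, for each $t'$, such $b$ make up a proportion of at most $2^{1-r}\leq1/r$. Thus the proportion of $b$ with non-trivial stabilizer in $H$ is at most $2|H|/r$.

This stabilizer depends only on the restriction of $b$ to $E\setminus\{0\}$. Summing the $D_b$ with a given restriction produces $L$-submodules which are permuted by $H$. Let $D'$ be the sum over the regular orbits, and $D''$ the sum over the others.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem_sym}
Fix a faithful action of $L$ by even permutations. For all large $n$ there is a $\delta$-free pair $(\Sym_n,\Alt(n))$ in which $L$ acts in the given way, fixing the remaining points, and $H$ acts semiregularly on a set $\Omega$ disjoint from the support of $L$, fixing all points outside $\Omega$.
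\begin{proof}
Fix a large integer $j$. For $r\in\{3,5\}$ put $X=Y=(\F_rH)^j$ and $E_r=X\times Y$. Choose $\Omega$ such that $|\Omega|$ is divisible by $|H||E_3||E_5|$ and $b:=n-|\Omega|$ is bounded independently of $n$. Given $k$, choose $r\neq\operatorname{char}k$ and put $E=E_r$. The action of $H$ on $\Omega$ extends to a semiregular action of $E\rtimes H$. Identify $\Omega$ with $X\times Y\times Z$ so that $E$ acts by translations. We may assume $|Z|\geq5$.

\emph{First claim: there are $\sigma_1,\ldots,\sigma_4\in\Sym_n$, each centralizing $X$ or $Y$, such that $E$ and its conjugates under the $\sigma_i$ generate $\Alt(\Omega)$.} The $3$-cycles in a permutation group generate the product of the alternating groups on their orbits. We call these orbits \emph{cells}. The group permutes its cells.

Take $1\neq g\in Y$ and number the points of $Y\times Z$ cyclically so that $g=(0,\ldots,r-1)(r,\ldots,2r-1)\cdots$. Let $\sigma_1=(0,1)$ and let $\sigma_2$ be the shift $i\mapsto i+1$. Acting on $\Omega$ through the last two coordinates, they centralize $X$. Let $g_1$ and $g_2$ be the corresponding conjugates of $g$. On $Y\times Z$, the element $g_1g^{-1}$ is a $3$-cycle on $\{0,1,2\}$. The cell of $\langle g,g_1,g_2\rangle$ containing these points is stable under $g$ and $g_2$, since both map $1$ to $2$. As $\langle g,g_2\rangle$ is transitive, we get $\langle g,g_1,g_2\rangle=\Alt(Y\times Z)$. In the same way, $\sigma_3$ and $\sigma_4$ provide $\Alt(X\times Z)$.

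Now take distinct $z_0,\ldots,z_4\in Z$, a $3$-cycle on $\{y\}\times\{z_0,z_1,z_2\}$ in the first of these groups, and a $3$-cycle on $\{x\}\times\{z_0,z_3,z_4\}$ in the second. Their supports in $\Omega$ meet only in $(x,y,z_0)$. So their commutator is a $3$-cycle on $\Omega$, supported in $\{x\}\times\{y\}\times Z$ and moving this point. Applying the stabilizers of the point in the two groups, we see that its cell contains $\{x\}\times Y\times Z$ and $X\times\{y\}\times Z$. The cell is then stable under both groups, so it is $\Omega$. This proves the claim.

Let $D$ be a simple $k\Sym_n$-module of dimension $d$ with $D^{\Alt(n)}=0$.

\emph{Second claim: $\dim D^{\Alt(\Omega)}\leq d/s$ whenever $sb\leq n-3$.} Choose subsets $\Omega_1,\ldots,\Omega_s$ whose complements are pairwise disjoint and of size $b$. Suppose $\sum v_i=0$ with $v_i$ fixed by $\Alt(\Omega_i)$. Then $v_1$ is also fixed by $\Alt(\Omega_2\cap\cdots\cap\Omega_s)$, which together with $\Alt(\Omega_1)$ generates $\Alt(n)$. So $v_1=0$, and likewise every $v_i=0$. The $s$ fixed spaces are thus independent, and they have equal dimension.

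All non-trivial elements of $E$ are conjugate in $\Sym_n$, so the (Brauer) character of $D$ has a constant value $\kappa$ on them. Hence $\dim D^{U}=\kappa+(d-\kappa)/|U|$ for $U\leq E$, and each non-trivial character of $E$ has multiplicity $(d-\kappa)/|E|\leq2d/|E|$. In particular $D^E$ has codimension at most $2d/3^j$ in both $D^X$ and $D^Y$. Each $\sigma_i$ stabilizes one of these two spaces, so $D^E\cap\sigma_iD^E$ has codimension at most $2d/3^j$ in $D^E$. The two claims now give
\begin{equation}
\dim D^E\leq 8d/3^j+d/s.
\end{equation}
The eigenspaces of $E$ are $L$-submodules which are permuted by $H$. Let $D'$ be the sum of those whose character has trivial stabilizer, and $D''$ the sum of the others. An element $h\neq1$ fixes a proportion of at most $9^{-j}$ of the characters of $E$. So $\dim D''\leq(8/3^j+1/s+2|H|/9^j)\,d$. Choose first $j$ and then $n$ large enough.
\end{proof}
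\end{lemma}

\section{Groups of Units of Composite Order}\label{sec_main}

It remains to find stable homomorphisms which do not come from homomorphisms. We start with cyclic $p$-groups. The resolution by null projectives in the next proof is modeled on the squeezed resolutions of \cite{Ben}.

\begin{theorem}\label{thm_cyclic}
Let $H$ be cyclic of order $p^a$ with $a\geq2$, and assume $H_1(L,\Z_p)=H_2(L,\Z_p)=0$. Let $\varphi_0,\ldots,\varphi_m:H\to L$ be homomorphisms with images of order at most $p$, and let $c_0,\ldots,c_m$ be integers with sum one. Then $\theta=\sum_ic_i\chi_{\varphi_i}$ is a stable homomorphism.
\begin{proof}
Condition (i) of Definition \ref{def_stable} is clear, and Remark \ref{rem_good} covers all $\ell\neq p$. Let $\bar H$ be the quotient of $H$ of order $p$, and let $\varphi$ be one of the $\varphi_i$. We first work with $\Z_p[\bar H\times L]$-modules. The kernel $I$ of the augmentation ${}_\varphi\Z_pL\to\Z_p$ satisfies $I_L=H_1(L,\Z_p)=0$. So $L$ acts non-trivially on every simple quotient of $I$, and the projective cover $Q_0$ of $I$ is null. The kernel of $Q_0\to I$ has coinvariants $H_1(L,I)=H_2(L,\Z_p)=0$, so its projective cover $Q_1$ is null as well. We obtain a complex
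\begin{equation}
Y=\left(Q_1\to Q_0\to{}_\varphi\Z_pL\right)
\end{equation}
with homology $\Z_p$ in degree zero, a module $W$ in degree two, and none elsewhere. The obstruction to splitting $Y\to\Z_p$ in the derived category of $\Z_p\bar H$ is a class $\xi\in H^3(\bar H,W)$.

By periodicity $\xi=t\cup\eta$, where $t$ generates $H^2(\bar H,\Z)$ and $\eta\in H^1(\bar H,W)$. The inflation of $t$ to $H^2(H,\Z)=\Hom(H,\Q/\Z)$ is divisible by $p$, while $p\eta=0$. So $\xi$ inflates to zero, and $Y\to\Z_p$ splits in the derived category of $\Z_pH$.

By adjunction a splitting gives a morphism ${}_1\Z_pL\to Y$ in the derived category of $\Z_p[H\times L]$ which commutes with the augmentations. It induces an isomorphism on derived $L$-coinvariants, both of which are $\Z_p$. Let $C_\varphi$ be the direct sum of its cone, $Q_0$ and $Q_1[1]$. This complex is perfect over $\Z_pL$, its derived coinvariants vanish, and its character is $\chi_\varphi-\chi_1$. Now apply Lemma \ref{lem_complex} to the sum of ${}_1\Z_pL$ and, for each $i$, $|c_i|$ copies of $C_{\varphi_i}$, shifted by one if $c_i<0$.
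\end{proof}
\end{theorem}

\begin{remark}\label{rem_agl}
The solvable group $L=\F_{p^3}\rtimes\F_{p^3}^\times$ satisfies the hypothesis. Its first two homology groups over $\Z_p$ are the coinvariants of $\F_{p^3}^\times$ on $\F_{p^3}$ and on $\bigwedge^2_{\F_p}\F_{p^3}$. A generator $\gamma$ has the eigenvalues $\gamma^{p^i}$ with $0\leq i\leq 2$ on the first space, and $\gamma^{p^i+p^j}$ with $0\leq i<j\leq2$ on the second. None of them is $1$, since $p+p^2<p^3-1$. By the K\"unneth formula, direct powers of $L$ satisfy the hypothesis too.
\end{remark}

\begin{theorem}\label{thm_sym}
Let $p$ be a prime, let $a\geq2$, and let $c_0,\ldots,c_m$ be integers with sum one. For all large $n$ there is a unit of order $p^a$ in $\V(\Z\Sym_n)$ whose partial augmentations are $c_0,\ldots,c_m$ on $m+1$ distinct classes and zero on all others. In particular $\V(\Z\Sym_n)$ contains units of order $p^a$ which are not rationally conjugate to any element of $\Sym_n$.
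\begin{proof}
Let $H=\langle x\rangle$ have order $p^a$, and let $L$ be the $m$-th direct power of the group in Remark \ref{rem_agl}. It acts by even permutations on two copies of the disjoint union of $m$ affine lines. Let $\varphi_i(x)$ be a non-trivial translation in each of the first $i$ factors, and trivial in the others. Apply Theorems \ref{thm_cyclic} and \ref{thm_real} to the pair from Lemma \ref{lem_sym}. The elements $x\varphi_i(x)$ have different numbers of fixed points, so by (\ref{eq_pa}) the unit $\alpha(x)$ is as required. For the last statement take $(c_0,c_1)=(2,-1)$.
\end{proof}
\end{theorem}

We turn to $H=\F_p^2$. Let $\OO$ have residue field $\F_{p^2}$, with Teichm\"uller map $s\mapsto\hat s$. Fix a primitive $p$-th root of unity $\zeta$ and put $\psi(t)=\zeta^t$ for $t\in\F_p$. Put $w=-p$ and fix $\varpi\in\Z_p[\zeta]$ with $\varpi^{p-1}=w$. Let $V$ be the additive group of $\F_{p^2}$. We label the characters of $V$ by $s\in\F_{p^2}$ via $v\mapsto\psi(\Tr sv)$, and those of $H$ by $\lambda\in\F_p^2$ via $h\mapsto\psi(\lambda_1h_1+\lambda_2h_2)$. The following coordinates are those of \cite{TO} and \cite{Ray}.

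\begin{lemma}\label{lem_coord}
With $f(x)=x^p-wx$ we have
\begin{equation}
\OO V=\OO[X_1,X_2]/(X_1^p-wX_2,\ X_2^p-wX_1),\qquad \OO H=\OO[x_1,x_2]/(f(x_1),f(x_2)).
\end{equation}
The character $s$ maps $(X_1,X_2)$ to $(\varpi\hat s,\varpi\hat s^p)$, and the character $\lambda$ maps $x_i$ to $\varpi\hat\lambda_i$.
\begin{proof}
Write $\langle v\rangle$ for $v$ as an element of $\OO V$. For $i=0,1$ the character $s$ maps $\sum_{v\neq0}\hat v^{-p^i}(\langle v\rangle-1)$ to $\hat s^{p^i}\tau$, where
$\tau=\sum_{v\neq0}\hat v^{-1}(\psi(\Tr v)-1)\equiv1-\zeta \bmod (1-\zeta)^2$.
The automorphism $\zeta\mapsto\zeta^t$ multiplies both $\tau$ and $\varpi$ by $\hat t$, so $\tau/\varpi\in\OO^\times$. Dividing the two elements by this unit gives $X_1$ and $X_2$. The relations can be checked on characters. The images of $X_1,X_2$ form a basis of the radical of $\F_{p^2}V$ modulo its square, which is $\F_{p^2}\otimes_{\F_p}V$. So they generate $\OO V$, and the presentation follows by comparing ranks. The same argument applies to each factor $\F_p$ of $H$.
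\end{proof}
\end{lemma}

Let $T$ be the kernel of the norm $\Nm:\F_{p^2}^\times\to\F_p^\times$, and put $J=V\rtimes T$. The classes of $J$ contained in $V$ are the fibers of the norm. Define a class function $\theta_0$ on $H\times J$ by
\begin{equation}\label{eq_theta0}
\eps_y(\theta_0,h)=\begin{cases}1&\textrm{if $y\in V$ and $\Nm(y)=h_1h_2$,}\\0&\textrm{otherwise.}\end{cases}
\end{equation}
It resembles the character of a homomorphism which kills both coordinate axes of $H$ and nothing else.

\begin{lemma}\label{lem_quadric}
We have $\theta_0=\chi_{M^+}-\chi_{M^-}$ for a normalized $(H,J)$-lattice $M^+$ and a null $(H,J)$-lattice $M^-$ over $\OO$.
\begin{proof}
Put $A=\OO V$. The cyclic group $T$ of order $p+1$ acts on $X_1$ by a faithful character and on $X_2$ by its inverse. So $\OO J$-modules are the same as $\Z/(p+1)$-graded $A$-modules, where $X_1$ has weight $1$ and $X_2$ has weight $-1$. The $J$-coinvariants of a module are the part of weight zero of its quotient by $(X_1,X_2)$. We give $x_1,x_2$ weight zero.

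\emph{The complex.} Put $\nu=X_1X_2$ and $B=A[x_1,x_2]/(x_1x_2-\nu)$, where the $x_i$ are for now polynomial variables. Let $C^1$ be the free $B$-module on one generator of weight $1$. Let $C^0$ be the $B$-module with generators $v_0,\ldots,v_{p+1}$, where $v_i$ has weight $1-i$, and relations
\begin{equation}\label{eq_rel}
x_1v_i=X_1v_{i+1},\qquad x_2v_{i+1}=X_2v_i\qquad(0\leq i\leq p).
\end{equation}
Put $v_{-j}=x_2^jv_0$ and $v_{p+1+j}=x_1^jv_{p+1}$ for $j>0$. The $v_i$ with $i\in\Z$ span $C^0$ over $A$, and they are a basis. Indeed, on the free $A$-module with this basis one can define an action of $B$ by (\ref{eq_rel}) together with
\begin{equation}
x_1v_i=\nu v_{i+1},\quad x_2v_{i+1}=v_i\quad(i<0),\qquad\qquad x_1v_i=v_{i+1},\quad x_2v_{i+1}=\nu v_i\quad(i>p).
\end{equation}
Define elements of $B$ by
\begin{equation}
g_0=f(x_2),\qquad g_i=X_2^ix_2^{p-i}-X_1^{p+1-i}x_1^{i-1}\quad(1\leq i\leq p),\qquad g_{p+1}=-f(x_1).
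\end{equation}
We claim that
\begin{equation}\label{eq_id}
x_1g_i=X_1g_{i+1},\qquad x_2g_{i+1}=X_2g_i,\qquad g_iv_0=g_0v_i,\qquad g_iv_{p+1}=g_{p+1}v_i,
\end{equation}
where $0\leq i\leq p$ in the first two identities and $0\leq i\leq p+1$ in the others. Exchanging the indices $1$ and $2$ of the variables, and $v_i$ with $v_{p+1-i}$, sends $g_i$ to $-g_{p+1-i}$. So it suffices to check the first and the third. The first follows from $x_1x_2=X_1X_2$, using also $X_1^p=wX_2$ for $i=0$ and $X_2^p=wX_1$ for $i=p$. For the third, (\ref{eq_rel}) gives
\begin{align*}
x_2^pv_i&=X_2^ix_2^{p-i}v_0,& wx_2v_i&=X_1^pv_{i-1}=X_1^{p+1-i}x_1^{i-1}v_0\qquad(1\leq i\leq p),\\
x_2^pv_{p+1}&=X_2^pv_1=wx_1v_0,& wx_2v_{p+1}&=X_1^pv_p=x_1^pv_0.
\end{align*}

By the first two identities in (\ref{eq_id}), $v_i\mapsto g_i$ defines a weight-preserving $B$-linear map $d:C^0\to C^1$. Call this complex $C$. Define $B$-linear maps $e_1,e_2:C^1\to C^0$ by $e_1(1)=-v_{p+1}$ and $e_2(1)=v_0$. They preserve weights, and by the last two identities both $de_i$ and $e_id$ are multiplication by $f(x_i)$. So $C$ is a differential graded module over the Koszul algebra of $f(x_1),f(x_2)$ over $\OO J[x_1,x_2]$. This algebra maps quasi-isomorphically onto $\OO[H\times J]$. Hence $C$ is quasi-isomorphic to a complex of $\OO[H\times J]$-modules (see \cite[6.1]{Kel}), and we regard it as such.

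Since $f$ is monic, $d$ maps the $v_i$ with $i\notin\{1,\ldots,p\}$ to part of an $A$-basis of $C^1$. This basis is completed by $1$ and the $x_1^j,x_2^j$ with $0<j<p$. So $C$ is perfect over $\OO J$. Its terms are projective over $\OO J$, and the only basis vector of weight zero is $v_1$. The derived coinvariants are therefore $\OO v_1$, on which $x_1$ and $x_2$ act as zero by (\ref{eq_rel}). This is the trivial $\OO H$-module.

Let $U$ be the sum of the permutation modules of $H$ on the cosets of its two axes. Let $\tilde C$ be the direct sum of $C$ and the null lattice $U\otimes_\OO A$, with $U$ in weight $1$. Lemma \ref{lem_complex} applies to $\tilde C$, so it remains to show that $\chi_{\tilde C}=\theta_0$.

\emph{The character.} For $t\in\F_p$ let $Q_t$ be the sum of the characters $\lambda$ of $H$ with $\lambda_1\lambda_2=t$. Then $U$ affords $1+Q_0$. Extend scalars to the field of fractions $K$ of $\OO[\zeta]$, and consider the part of $C$ on which $V$ acts by the character $s$.

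If $s\neq0$, then $X_1$ and $X_2$ become non-zero scalars. The complex becomes multiplication by $f(x_2)$ on $K[x_2,x_2^{-1}]$, with $x_1x_2=\varpi^2\hat s^{p+1}$. It has the character $-Q_{\Nm(s)}$. If $s=0$, then each weight other than $1$ contributes the trivial character. In weight $1$ we get an injection $K[x_2]v_0\oplus K[x_1]v_{p+1}\to K[x_1,x_2]/(x_1x_2)$ whose cokernel affords $Q_0$.

For $\tilde C$ we thus find $1+Q_0-Q_{\Nm(s)}$ for each $s\neq0$, and the trivial character in each of the $p+1$ weights for $s=0$. Elements of $J\setminus V$ permute the $s\neq0$ without fixed points. So $\chi_{\tilde C}(h,y)=0$ for $y\notin V$. Write $[\,\cdot\,]$ for the truth value of a condition. For $v\in V$ we get
\begin{equation}
\chi_{\tilde C}(h,v)=p+p^2[v=0]\,(1+Q_0(h))-\sum_{\lambda_1\lambda_2=\Nm(s)}\psi(\lambda_1h_1+\lambda_2h_2+\Tr sv),
\end{equation}
where the sum is over pairs $(\lambda,s)$. For $t\neq0$, completing the square gives
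\begin{equation*}
\sum_\lambda\psi(t\lambda_1\lambda_2+\lambda_1h_1+\lambda_2h_2)=p\,\psi(-h_1h_2/t),\qquad
\sum_s\psi(-t\Nm(s)+\Tr sv)=-p\,\psi(\Nm(v)/t).
\end{equation*}
Expressing the condition $\lambda_1\lambda_2=\Nm(s)$ as an average over $t\in\F_p$, we see that the sum over $(\lambda,s)$ equals $p^3[h=0][v=0]-p^2[\Nm(v)=h_1h_2]+p$. Since $1+Q_0(h)=p[h_1=0]+p[h_2=0]$, it follows that
\begin{equation}
\chi_{\tilde C}(h,v)=p^2[\Nm(v)=h_1h_2]+p^3[v=0][h_1h_2=0].
\end{equation}
The centralizer of $v$ has order $p^2$ if $v\neq0$ and $p^2+p^3$ if $v=0$. So this is $\theta_0(h,v)$.
\end{proof}
\end{lemma}

The complex $C$ was found through the correspondence of \cite{Orl} between complete intersections and matrix factorizations. Our lattices are defined over $\OO$, and we have to enlarge $J$ in order to descend to $\Z_p$.

\begin{theorem}\label{thm_elem}
Let $H=\F_p^2$ and $L=J\wr C_2$. For $h\in H$ choose $v_h\in V$ of norm $h_1h_2$. There is a stable homomorphism $\theta$ from $H$ to $L$ such that $\eps_y(\theta,h)$ is one on the class of $(v_h,v_h)$ and zero elsewhere.
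\begin{proof}
Let $\theta$ be induced from the class function $(h,y,y')\mapsto\theta_0(h,y)\theta_0(h,y')$ of $H\times J\times J$. It has the stated values. By Lemma \ref{lem_quadric}, $\theta_0$ is a virtual character, and its values are rational. The irreducible characters of $H\times J$ have Schur index one, because each non-linear irreducible character of $J$ contains the trivial character of $T$ exactly once. So $\theta_0$, and with it $\theta$, is a difference of characters of rational modules. This gives (i) of Definition \ref{def_stable}, and Remark \ref{rem_good} covers all $\ell\neq p$.

Let $M^\pm$ be as in Lemma \ref{lem_quadric}. Their Frobenius conjugates also represent $\theta_0$. Hence $\theta$ is the difference of the characters of the $(H,L)$-lattices induced from
\begin{equation}
(M^+\otimes{}^\sigma M^+)\oplus(M^-\otimes{}^\sigma M^-)\qquad\textrm{and}\qquad(M^+\otimes{}^\sigma M^-)\oplus(M^-\otimes{}^\sigma M^+),
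\end{equation}
with $H$ acting diagonally. The first is normalized and the second is null. On either one, applying $\sigma$ has the same effect as exchanging the two factors $J$, and this exchange is conjugation by an element of $L$. By Lemma \ref{lem_descent} both induced lattices are defined over $\Z_p$.
\end{proof}
\end{theorem}

\begin{lemma}\label{lem_pq}
Let $H=L=\langle a\rangle\rtimes\langle b\rangle$, possibly a direct product, where $a$ and $b$ have distinct prime orders $p$ and $q$. Let $\pi$ be the projection onto $\langle b\rangle$. Then $\theta=\chi_{\mathrm{id}}-\chi_\pi+\chi_1$ is a stable homomorphism.
\begin{proof}
Condition (i) is clear. For $\ell\neq q$ let $e=q^{-1}\sum_ib^i$. The homomorphisms $\pi$ and $1$ give the same action on $e\Z_\ell L$, and $(1-e)\Z_\ell L$ is null for both. So $\chi_1-\chi_\pi$ is a difference of characters of null lattices. For $\ell=q$ the same argument applies to $\chi_{\mathrm{id}}-\chi_\pi$, with $e=p^{-1}\sum_ia^i$. In each case the remaining term of $\theta$ is the character of a normalized lattice.
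\end{proof}
\end{lemma}

Call a homomorphism $H\to\V(\Z G)$ \emph{exotic} if it is not rationally conjugate to a homomorphism $H\to G$. Equivalently, its image is not rationally conjugate to a subgroup of $G$.

\begin{lemma}\label{lem_sub}
Let $H_0\leq H$, and let $\alpha_0:H_0\to\V(\Z G_0)$ be exotic. Then there is an injective exotic homomorphism $H\to\V(\Z G)$, where $G=G_0^{H/H_0}\rtimes H$.
\begin{proof}
Choose coset representatives $t$, among them $1$, and write $ht=t'h_t$ with $t'$ a representative and $h_t\in H_0$. Then $\alpha(h)=h\cdot\bigotimes_t\alpha_0(h_t)$ defines an injective homomorphism to $\V(\Z G)$. Suppose that $\rho:H\to G$ has the same partial augmentations. Its composite with $G\to H$ maps each element to a conjugate, so it is an automorphism of $H$. Composing $\rho$ with the inverse does not change partial augmentations. So we may assume that $\rho(h)$ maps to $h$.

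Put $G_1=G_0^{H/H_0}\rtimes H_0$. Projection to the coordinate $1$ is a homomorphism $G_1\to G_0$. It takes $\alpha|_{H_0}$ to $\alpha_0$, and $\rho|_{H_0}$ to some $\rho_0:H_0\to G_0$. Let $\chi$ and $\xi$ be characters of $G_0$ and $H_0$, and induce the character $\chi\xi$ from $G_1$ to $G$. Both $\alpha(h)$ and $\rho(h)$ permute the components of the induced module in the way $h$ does. So its restrictions along $\alpha$ and $\rho$ are induced from the characters $\xi\cdot(\chi\circ\alpha_0)$ and $\xi\cdot(\chi\circ\rho_0)$ of $H_0$.

With $\Delta=\chi\circ\alpha_0-\chi\circ\rho_0$, it follows that $\xi\Delta$ induces to zero. By linearity this holds for every class function $\xi$, and $\xi=\bar\Delta$ gives $\Delta=0$. As $\chi$ was arbitrary, $\alpha_0$ and $\rho_0$ have the same partial augmentations. This contradicts the assumption on $\alpha_0$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm_all}
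Let $H$ be a finite group whose order is neither one nor a prime. There is a finite group $G$ such that $\V(\Z G)$ has a subgroup isomorphic to $H$ which is not rationally conjugate to a subgroup of $G$. If $H$ is solvable, then $G$ may be chosen solvable.
\begin{proof}
If $H$ has no subgroup of order $p^2$ for any $p$, then its order is squarefree. It is then solvable and has a Hall subgroup of order $pq$. By Lemma \ref{lem_sub} it therefore suffices to find a solvable $G$ when $|H|$ is $p^2$ or $pq$.

For $H=C_{p^2}$ take $\theta=2\chi_1-\chi_\varphi$ from Theorem \ref{thm_cyclic}, with $L$ as in Remark \ref{rem_agl} and $\varphi\neq1$. In the other cases take $\theta$ from Theorem \ref{thm_elem} or Lemma \ref{lem_pq}. The group $L$ is always solvable, and hence so is the group $G$ of Lemma \ref{lem_wreath}. Let $\alpha$ be given by Theorem \ref{thm_real}, and suppose that $\rho:H\to G$ has the same partial augmentations.

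For $g\in G$ let $\Phi(g)$ be the set of points of $E$ which are fixed by $g$ and at which $g$ has a non-trivial coordinate. Then $\Phi(zgz^{-1})=z\Phi(g)$ for $z\in G$. For $h\in H$ and $1\neq y\in L$ we have $\Phi(h)=\emptyset$ and $\Phi(hy)=\{0\}$. So $hy$ is not conjugate to $h$, and (\ref{eq_pa}) gives
\begin{equation}
\eps_h(\rho(h))=\eps_1(\theta,h).
\end{equation}
For a generator $h$ of $C_{p^2}$ the right hand side is $2$, which is impossible.

In the other cases $H$ is generated by elements $h$ with $\eps_1(\theta,h)=1$. These are the elements of the two axes in Theorem \ref{thm_elem}, and the elements outside $\langle a\rangle$ in Lemma \ref{lem_pq}. For them $\rho(h)$ is conjugate to $h$, so $\Phi(\rho(h))=\emptyset$. If $H=\F_p^2$ put $a=(1,1)$. In both cases $\langle a\rangle$ is normal of order $p$, and by (\ref{eq_pa}) the element $\rho(a)$ is conjugate to $ay$ for some $1\neq y\in L$. So $\Phi(\rho(a))$ consists of a single point $\omega$. All generators of $\langle\rho(a)\rangle$ have the same set $\Phi$, so $\rho(H)$ fixes $\omega$. The coordinate of $\rho$ at $\omega$ is then a homomorphism $H\to\tilde L$. It is non-trivial on $a$ but trivial on a generating set, a contradiction.
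\end{proof}
\end{theorem}

\begin{example}
For $p=2$ the behavior in (\ref{eq_theta0}) can be read off from a defect two block. Let $\OO$ have residue field $\F_4$, and let $e\in\OO A_5$ be a primitive idempotent belonging to the trivial module. The constituents of $e\OO A_5$ have degrees $1,3,3,5$, and each occurs once. By \cite[Remark 4.2]{Eis},
\begin{equation}
e\OO A_5e=\OO\cdot(1,1,1,1)+\left\{z\in(2\OO)^4\ \middle|\ z_1+z_2+z_3+z_4\in4\OO\right\}.
\end{equation}
This order contains the commuting involutions $u_1=(1,1,-1,-1)$ and $u_2=(1,-1,1,-1)$. They turn $M=e\OO A_5$ into a normalized $(C_2\times C_2,A_5)$-lattice. On an involution $t\in A_5$ the four characters take the values $1,-1,-1,1$, and the centralizer of $t$ has order four. This gives
\begin{equation}
\begin{array}{c|cccc}
h&1&u_1&u_2&u_1u_2\\ \hline
\eps_t(\chi_M,h)&0&0&0&1
\end{array}
\end{equation}
No homomorphism $C_2\times C_2\to A_5$ has these values.
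\end{example}

\end{document}
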